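\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sg}{\mathscr{G}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Fa}{\mathscr{F}^{\mathrm{a}}}
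\newcommand{\Fwa}{\mathscr{F}^{\mathrm{wa}}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\rg}{\mathrm{R}\Gamma}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title{$p$-adic \'etale cohomology of admissible period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\neq2$, Colmez, Dospinescu, Hauseux and Nizio{\l} expressed the compactly supported $p$-torsion and $p$-adic \'etale cohomology of basic weakly admissible period domains in terms of generalized Steinberg representations. We extend their theorem to the admissible period domains of local Shimura data. The Tits building over $\Q_p$ has to be replaced by a part of bounded height of the Tits building over the function field of the Fargues--Fontaine curve. Its part of height zero gives back their formula, for all $p$.

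Three new phenomena occur on the admissible locus. The cohomology can have infinite length, and does for every simple formal $p$-divisible group outside the Lubin--Tate case and its dual. The Galois action need not be semisimple. Finally, the integral formula requires a lower bound on $p$ which is linear in the dimension, and our bound is optimal up to a constant factor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. A local Shimura datum determines two open subspaces of a flag variety $\sF$. One is the weakly admissible locus $\Fwa$ of Rapoport and Zink \cite{RZ}. The other is the admissible locus $\Fa\subset\Fwa$, which is the image of the period morphism and the base of the tower of local Shimura varieties. For basic isocrystals they coincide only in a short list of cases \cite{Ha,CFS}.

The complement of $\Fwa$ is a union of profinite families of Schubert varieties. Orlik \cite{Ol} used this to compute the compactly supported $\ell$-torsion cohomology of $\Fwa$ in the basic case, for suitable $\ell\neq p$. Colmez, Dospinescu, Hauseux and Nizio{\l} \cite{CDHN} proved that his formula remains true for $\ell=p\neq2$, and Pignon-Ywanne \cite{PY} later established mod $p$ Poincar\'e duality for these spaces. The problem of describing the cohomology of $\Fa$ is raised in \cite[Rem.~1.5(3)]{CDHN}.

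In this paper we extend the theorem of \cite{CDHN} to $\Fa$. The formula keeps its shape: it has one term for each Galois orbit of Schubert cells, and this term is a Tate twist of a permutation representation tensored with the cohomology of a piece of a building. The building is new, and its sets of simplices have positive dimension. We also compute enough of its cohomology to show that no finite sum of generalized Steinberg representations can give the answer in general.

\subsection{Notation}\label{notation}
Let $C$ be the completion of $\overline\Q_p$. Let $G$ be a connected reductive group over $\Q_p$, let $b\in G(\breve\Q_p)$ be $s$-decent, and let $\{\mu\}$ be a conjugacy class of geometric cocharacters, with field of definition $E$. Put $q=p^s$ and $E_s=E\Q_q$, and let $\sg_{E_s}$ be the absolute Galois group of $E_s$. We write $J$ for the $\sigma$-centralizer of $b$, $\sF$ for the flag variety of $\{\mu\}$ over $E_s$, and $d=\dim\sF$.

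\emph{Except in statements about $\Fwa$, we assume that $\mu$ is minuscule.} The element $b$ defines a $G$-bundle $\sE_b$ on the Fargues--Fontaine curve, and a point $x$ of $\sF$ defines a modification $\sE_{b,x}$ of it. Let $\Fa\subset\sF$ be the open locus where $\sE_{b,x}$ is semistable. When $[b]\in B(G,\mu)$, that is, for a local Shimura datum, this is the usual admissible locus. We shall not need this condition on $b$.

The coefficient ring $\Lambda$ is $\Z/p^n$, $\Z_p$ or $\Q_p$. Cohomology with coefficients in $\Z_p$ is the derived limit of cohomology with coefficients in $\Z/p^n$, and we invert $p$ to get $\Q_p$-coefficients. So $H^*_c$ is the continuous compactly supported \'etale cohomology of \cite{CDHN}.

We use the based root datum of $G$ with its Galois action, and take $\mu$ dominant. Let $W^\mu$ be the set of elements of the absolute Weyl group which are shortest in their coset modulo the stabilizer of $\mu$. For an orbit $[w]\in W^\mu/\sg_{E_s}$, let $l_{[w]}$ be the length of $w$, and let $\rho_{[w]}$ be the $\sg_{E_s}$-module of functions $[w]\to\Lambda(-l_{[w]})$.

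Let $\Delta$ be the set of $\sg_{\Q_p}$-orbits of simple roots. A parabolic subgroup has \emph{type} $I\subset\Delta$ if the simple roots of its Levi quotient are those in $I$. For each $\alpha\in\Delta\smallsetminus I$ it lies in a unique parabolic subgroup of type $\Delta\smallsetminus\{\alpha\}$, which we call its \emph{$\alpha$-vertex}. Let $\delta_\alpha$ be the sum of the roots in the unipotent radical of the standard $\alpha$-vertex. The relative simple roots of $J$, for $b$ basic, form a subset $\Delta_J\subset\Delta$, and we put
\[
I_{[w]}=\{\alpha\in\Delta_J:\langle\delta_\alpha,w\mu\rangle\leq0\}.
\]
For $I\subset\Delta_J$, let $P_I\subset J$ be the standard parabolic subgroup, let $X_I=J(\Q_p)/P_I(\Q_p)$, and let $v_I(\Lambda)$ be the generalized Steinberg representation: continuous functions $X_I\to\Lambda$ modulo the sum of those coming from the $X_{I'}$, $I'\supsetneq I$.

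We now describe what replaces $v_{I_{[w]}}$. Let $Q$ be a parabolic subgroup of the generic fibre of the group scheme $\Aut(\sE_b)$. The Lie algebra of its unipotent radical extends to a subbundle $\fn_Q\subset\ad\sE_b$, and the \emph{height} of $Q$ is
\[
\hgt(Q)=-\deg\fn_Q .
\]
The $Q$ of type $I$ whose vertices $Q_\alpha$ satisfy
\[
\hgt(Q_\alpha)<\langle\delta_\alpha,w\mu\rangle\qquad(\alpha\in\Delta\smallsetminus I)
\]
are the points of a proper $v$-sheaf $\sX^{[w]}_I$ over $\F_q$, on which $J(\Q_p)$ acts (Section~\ref{heights}). We define
\begin{equation}\label{defv}
v^i_{[w]}(\Lambda)=H^i\Tot\Big(\Lambda\to\bigoplus_{|\Delta\smallsetminus I|=1}\rg(\sX^{[w]}_{I,C},\Lambda)\to\bigoplus_{|\Delta\smallsetminus I|=2}\rg(\sX^{[w]}_{I,C},\Lambda)\to\cdots\Big).
\end{equation}
If $b$ is basic, heights are nonnegative and the subgroups of height $0$ are the $\Q_p$-parabolic subgroups of $J$. Keeping only these turns the complex in \eqref{defv} into the standard resolution of $v_{I_{[w]}}(\Lambda)$, whose cohomology sits in degree $|\Delta_J\smallsetminus I_{[w]}|$.

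\subsection{The main result}
Here is the theorem that we extend.

\begin{theorem}[{\cite[Th.~1.2]{CDHN}}]\label{old}
Let $G$ be quasi-split, $b$ basic and $\mu$ arbitrary, with $\Fwa\neq\emptyset$. If $p\neq2$, then, as $J(\Q_p)\times\sg_{E_s}$-modules,
\[
H^*_c(\Fwa_C,\Lambda)\simeq\bigoplus_{[w]\in W^\mu/\sg_{E_s}}v_{I_{[w]}}(\Lambda)\otimes\rho_{[w]}\big[-2l_{[w]}-|\Delta_J\smallsetminus I_{[w]}|\big].
\]
\end{theorem}

Let $K$ be the smallest extension of $E_s$ such that $\sg_K$ acts trivially on $W^\mu$.

\begin{theorem}\label{main}
Let $G$ be any connected reductive group over $\Q_p$, and let $\mu$ be minuscule.
\begin{enumerate}
\item For all $b$ and all $p$, there is a $J(\Q_p)\times\sg_{E_s}$-equivariant spectral sequence
\[
E_2^{i,j}=\bigoplus_{2l_{[w]}=j}v^i_{[w]}(\Lambda)\otimes\rho_{[w]}\ \Longrightarrow\ H^{i+j}_c(\Fa_C,\Lambda).
\]
\item Let $b$ be basic. Then $\sg_{E_s}$ acts trivially on $v^i_{[w]}(\Lambda)$, and $v^i_{[w]}(\Z/p^n)$ is a smooth representation of $J(\Q_p)$. The groups $v^i_{[w]}(\Lambda)$ and $H^m_c(\Fa_C,\Lambda)$ do not change when $C$ is replaced by a complete algebraically closed extension.
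\item Let $b$ be basic, and assume that $\Lambda=\Q_p$ or that $[K(\mu_p):K]>d$. Then the spectral sequence degenerates: as $J(\Q_p)\times\sg_{E_s}$-modules,
\[
\gr H^m_c(\Fa_C,\Lambda)\simeq\bigoplus_{[w]\in W^\mu/\sg_{E_s}}v^{m-2l_{[w]}}_{[w]}(\Lambda)\otimes\rho_{[w]}.
\]
The filtration splits $J(\Q_p)$-equivariantly.
\end{enumerate}
Restricted to height $0$, the construction applies to $\Fwa$ for arbitrary $\mu$, and proves Theorem~\ref{old} for all $p$, including $p=2$.
\end{theorem}

If $G$ is an inner form of an unramified group, the condition on $p$ in (3) is $p>d+1$.

Theorem~\ref{main} differs from Theorem~\ref{old} in three ways. The $v^i_{[w]}$ are not asserted to be generalized Steinberg representations, the Galois action is given only on the associated graded, and there is a lower bound on $p$. Our second result shows that all three differences are unavoidable.

\begin{theorem}\label{sharp}
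\leavevmode
\begin{enumerate}
\item Let $G=\GL_h$ and $\mu=(1^k,0^{h-k})$, with $\gcd(k,h)=1$ and $2\leq k\leq h-2$, and let $[b]\in B(G,\mu)$ be basic. Define $r,e,l$ by
\[
eh-rk=1,\quad 0<r<h,\qquad l=(e+1)(r-e-1)+(k-e-1)(h-k).
\]
There are an element $w\in W^\mu$ of length $l$ and a perfectoid field $L$ of characteristic $p$, with an action of $J(\Q_p)$, such that
\[
v^2_{[w]}(\Lambda)=H^1(\sg_L,\Lambda),\qquad v^i_{[w]}(\Lambda)=0\ \text{ for }i\neq2 .
\]
For every $p$, the $J(\Q_p)$-representation $H^{2l+2}_c(\Fa_C,\F_p)$ has infinite length.
\item If moreover $(k,h)=(2,5)$, then for every $p$ and $\Lambda$ we have $H^m_c(\Fa_C,\Lambda)=0$ for $m\leq1$, $H^m_c(\Fa_C,\Lambda)=H^m(\sF_C,\Lambda)$ for $m\geq3$, and an exact sequence
\[
0\to H^1(\sg_L,\Lambda)\to H^2_c(\Fa_C,\Lambda)\to\Lambda(-1)\to0 .
\]
For $\Lambda=\Q_p$ it does not split as a sequence of $\sg_{E_s}$-modules.
\item For every $p$ there is a basic local Shimura datum for an inner form of a general linear group, with $d<8p$, whose spectral sequence does not degenerate for $\Lambda=\F_p$.
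\end{enumerate}
\end{theorem}

The field $L$ is explicit. The unit group of the maximal order in a division algebra $D$ of degree $r$ over $\Q_p$ acts on the one-dimensional formal group of height $rh$, and
\[
L\otimes_{\F_{p^h}}\F_{p^{rh}}=\F_{p^{rh}}((u^{1/p^\infty}))^{\sO_D^*},
\]
where $u$ is a parameter of this formal group.

\begin{remark}
The data in Theorem~\ref{sharp}(1) are those of the simple formal $p$-divisible groups of dimension $k$ and height $h$. For them $\Fwa$ is the whole Grassmannian, and its mod $p$ cohomology is finite. The values $k=1$ and $k=h-1$ give the Lubin--Tate case and its dual, where $\Fa=\mathbf P^{h-1}$. The Grassmannian of planes in dimension $5$ is the example of \cite{Ha}.
\end{remark}

\begin{remark}
The $v^i_{[w]}$ are defined, like the $v_I$, by spaces of parabolic subgroups, and they depend on $\mu$ only through the integers $\langle\delta_\alpha,w\mu\rangle$. We have no simpler description of them in general, and we do not prove that they are admissible. Nor do we treat the admissible locus in the $B^+_{\mathrm{dR}}$-Grassmannian for non-minuscule $\mu$.
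\end{remark}

\subsection{The proof of the main result}

\subsubsection{The geometric part}
A point $x$ lies outside $\Fa$ exactly when some maximal parabolic subgroup has negative height in $\sE_{b,x}$. The bundles $\sE_b$ and $\sE_{b,x}$ have the same generic fibre, and $x$ changes the height of $Q$ by an amount depending only on the Schubert cell of $x$ relative to $Q$. So the complement of $\Fa$ is again swept out by Schubert varieties.

Two difficulties prevent a direct use of Orlik's fundamental complex \cite{Ol}. The spaces of parabolic reductions of $\sE_b$ are not proper, and the Schubert variety attached to $Q$ does not vary continuously where the height of $Q$ drops. For the first, we take Drinfeld's compactification and collapse all points having the same generic reduction; spaces of generic reductions are familiar from the geometric Langlands program \cite{Ba}. For the second, we use only the cohomology sheaves of the family of Schubert varieties. They are quotients of the constant sheaf $H^*(\sF_C,\Lambda)$, so they can be read off from geometric points.

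It remains to show that the destabilizing parabolic subgroups of an unstable bundle form an acyclic complex. Contractibility of the underlying abstract simplicial complex would not suffice. We combine the Bruhat filtration, as in the work of Borel and Serre \cite{BS}, with the convexity of the degree found by Behrend \cite{Be}. The resulting resolution is in the spirit of the inversion of the Harder--Narasimhan recursion by Laumon and Rapoport \cite{LR}.

\subsubsection{The arithmetic part}
The $\sX^{[w]}_I$ do not involve an untilt, and for $b$ basic their Frobenius is the identity. A cohomological form of Drinfeld's lemma (compare \cite{SW,CKZ}) then shows that their cohomology comes from $\F_q$. This determines the Galois action on $E_2$, and degeneration follows from a weight argument, as in \cite{Ol,CDHN}. No computation of extension groups is needed, even for $\Fwa$.

In the examples, one of the $\sX^{[w]}_I$ is a quotient of a punctured perfectoid ball by the units of a division algebra. The same lemma reduces its cohomology to Artin--Schreier theory. This use of punctured Banach--Colmez spaces over a finite field follows Fargues \cite{Fa}.

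\section{Parabolic subgroups of bounded height}\label{heights}

We construct the $\sX_I^{[w]}$ and study the Galois action on their cohomology. The appendix contains the facts about $v$-sheaves that we use. Geometric points are always of rank one.

\subsection{Heights}
For a perfectoid space $S$ over $\F_q$, the Fargues--Fontaine curve is $X_S=Y_S/\varphi^{\Z}$, and $\sE_b$ is the trivial $G$-bundle on $Y_S$ with Frobenius $b\varphi$. When $S$ is a geometric point we use the schematic curve \cite{FF}. It is a Dedekind scheme, and $\Q_p$ is algebraically closed in its function field $\kk$.

Let $\sE$ be a $G$-bundle on this curve, and let $\GG$ be the adjoint group of the generic fibre of $\Aut(\sE)$. Let $G^*$ be the quasi-split inner form of the adjoint group of $G$. Then $\sE$ determines a $G^*$-bundle, which is generically trivial by Fargues \cite{FG}. Hence $\GG\simeq G^*_\kk$. In particular, $\Delta$ is the set of relative simple roots of $\GG$, and the relative root system does not change when we enlarge the geometric point.

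A parabolic subgroup $Q\subset\GG$ extends uniquely to a parabolic reduction over the curve. We put $\hgt_\sE(Q)=-\deg\fn_Q$, where $\fn_Q\subset\ad\sE$ is as in Section~\ref{notation}. This does not change when we enlarge the geometric point. The bundle $\sE$ is semistable if and only if every maximal parabolic subgroup has nonnegative height \cite{FG}, \cite[\S1]{CFS}.

\subsection{The spaces $\sX_I^{[w]}$}
For a vector bundle $\sV$ on $X_S$, let $\BC(\sV)$ be the $v$-sheaf $T\mapsto H^0(X_T,\sV)$. By \cite[II.2.16]{FS}, it is separated over $S$, and $(\BC(\sV)\smallsetminus0)/\Q_p^*$ is proper over $S$. In particular, the vanishing of a section of a vector bundle on the curve is a closed condition on the base.

\begin{lemma}\label{spaces}
For $\alpha\in\Delta$ and $e\in\Z$ there is a $v$-sheaf $\sX_{\alpha,e}$, proper over $\Spd\F_q$ and with an action of $J(\Q_p)$, whose geometric points are the parabolic subgroups of type $\Delta\smallsetminus\{\alpha\}$ and height $\leq e$ for $\sE_b$. Moreover:
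\begin{enumerate}
\item $\sX_{\alpha,e}$ is closed in $\sX_{\alpha,e+1}$.
\item Over a geometric point, a closed $\kk$-subvariety of a product of varieties of maximal parabolic subgroups of $\GG$ defines a closed subsheaf of the corresponding product of $\sX_{\alpha,e}$'s.
\item If $b$ is basic, the $q$-Frobenius of $\sX_{\alpha,e}$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fg$ be the Lie algebra of $G$, and let $n_\alpha$ be the rank of $\fn_Q$ for $Q$ of the given type. The map $Q\mapsto\det\fn_Q$ embeds the $\Q_p$-variety of such parabolic subgroups in $\mathbf P(\bigwedge^{n_\alpha}\fg)$. Put $\sV_\alpha=\bigwedge^{n_\alpha}\ad\sE_b$, and let
\[
\sQ_{\alpha,e}\subset\big(\BC(\sV_\alpha(e))\smallsetminus0\big)/\Q_p^*
\]
be the locus of sections satisfying the equations of this subvariety, twisted by $\sE_b$. It is closed, hence proper. A geometric point of $\sQ_{\alpha,e}$ is a subgroup $Q$ with a nonzero map $\sO(-e)\to\det\fn_Q$, up to a scalar. Such a map exists if and only if $\hgt(Q)\leq e$.

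The equation $v\wedge v'=0$ defines a closed subsheaf of $\sQ_{\alpha,e}\times\sQ_{\alpha,e}$. On geometric points it says that $Q=Q'$, so it is an equivalence relation. Let $\sX_{\alpha,e}$ be the quotient, which is proper.

A geometric point of $\sX_{\alpha,e}$ lifts to $\sQ_{\alpha,e}$ after a field extension, and there defines a line subbundle $\det\fn_Q\subset\sV_\alpha$. Its two pullbacks to the self-product of this $v$-cover are line subbundles with zero wedge product, so they are equal. Thus it descends \cite[II.2.1]{FS}. This gives the description of the geometric points.

Locally for the $v$-topology, we can multiply by a section of $\sO(1)$ which is nonzero on every fibre. The resulting map $\sX_{\alpha,e}\to\sX_{\alpha,e+1}$ is independent of the section and injective, which gives (1). For (2), clear denominators in multihomogeneous equations of the subvariety. They become maps of vector bundles $\bigotimes_\alpha\mathrm{Sym}^{m_\alpha}\sV_\alpha\to\sO(N)$, and the vanishing of their values is a closed condition.

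If $b$ is basic, the decency equation gives $(b\varphi)^s=\varphi^s$ on $\fg\otimes\sO_{Y_S}$. A section $v$ of $\sV_\alpha(e)$ satisfies $b\varphi(v)=p^ev$, hence $\varphi^s(v)=p^{es}v$. As $\varphi^s(v)$ is the pullback of $v$ by the $q$-Frobenius of $S$, this proves (3).
\end{proof}

Since $\delta_\alpha$ is Galois invariant, the integer $\langle\delta_\alpha,w\mu\rangle$ depends only on $[w]$. Let
\[
\sX_I^{[w]}\subset\prod_{\alpha\notin I}\sX_{\alpha,\langle\delta_\alpha,w\mu\rangle-1}
\]
be the locus where the $Q_\alpha$ are the vertices of a parabolic subgroup. It is closed, being defined by $G$-equivariant multihomogeneous equations. We have $\sX_\Delta^{[w]}=\Spd\F_q$, and there are projections $\sX^{[w]}_I\to\sX^{[w]}_{I'}$ for $I\subset I'$. As $\mu$ and $\delta_\alpha$ are dominant, $\sX^{[w]}_I$ is a closed subsheaf of $\sX_I:=\sX_I^{[1]}$.

For any diagram $Z_\bullet=(Z_I)_{I\subset\Delta}$ of this shape, $\Tot\rg(Z_\bullet,\Lambda)$ denotes the total complex with $\rg(Z_I,\Lambda)$ in column $|\Delta\smallsetminus I|$ and with the alternating sums of pullbacks as differentials. This is the meaning of \eqref{defv}.

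If $b$ is basic, then $\ad\sE_b=\mathrm{Lie}(J)\otimes\sO$. Its subbundles have degree $\leq0$, and those of degree $0$ come from subspaces of $\mathrm{Lie}(J)$. This justifies the description of height $0$ in the introduction.

\subsection{The Galois action}

\begin{proposition}\label{galois}
The representation $v^i_{[w]}(\Z/p^n)$ of $J(\Q_p)$ is smooth. If $b$ is basic, $\sg_{E_s}$ acts trivially on $v^i_{[w]}(\Lambda)$, and this group does not change when $C$ is enlarged.
\end{proposition}

\begin{proof}
Let $J_0\subset J(\Q_p)$ be a compact open subgroup. The $\sX_{I,C}^{[w]}$ are quasi-compact and quasi-separated. So replacing them by $J_0\times\sX_{I,C}^{[w]}$ in \eqref{defv} gives the locally constant functions $J_0\to v^i_{[w]}(\Z/p^n)$. Hence orbit maps are locally constant.

Let $V(C)$ be the complex in \eqref{defv}, and let $V_0$ be the same complex formed over $\F_q$. Let $\Fr_C$ be the automorphism of $V(C)$ induced by the $q$-Frobenius of $C^\flat$. By Lemma~\ref{drinfeld}, and a passage to the limit if $\Lambda$ is infinite, there is a distinguished triangle
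\[
V_0\to V(C)\xrightarrow{\Fr_C-1}V(C).
\]
If $b$ is basic, Lemma~\ref{spaces}(3) shows that $\Fr_C$ is induced by the absolute Frobenius of the $\sX^{[w]}_{I,C}$. It is therefore the identity on $H^*(V(C))$, and $H^*(V_0)\to H^*(V(C))$ is surjective. The group $\sg_{E_s}$ acts through $\F_q$-automorphisms of $C^\flat$, so it fixes the image of this map.

Let $C'$ be an extension of $C$. On the cohomology of the cone of $V(C)\to V(C')$, the operator $\Fr-1$ is invertible by the two triangles, and has square zero by the above. So the cone is acyclic.
\end{proof}

\section{The geometry of complements of admissible period domains}

We write $\partial=\sF_C\smallsetminus\Fa_C$, viewed as a closed subsheaf of the diamond of $\sF_C$. In this section $\Lambda=\Z/p^n$.

\subsection{The height after a modification}
Let $C'\supset C$ be complete and algebraically closed. The curve attached to $C'^\flat$ has a point $\infty$ with residue field $C'$, and $\sE_b$ is trivialized on the completed local ring $B^+_{\mathrm{dR}}(C')$. A parabolic subgroup $Q$ of the generic fibre thus has a fibre $Q_\infty\subset G_{C'}$.

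Let $t$ be a section of $\sO(1)$ with divisor $\infty$. Since $\mu$ is minuscule, the Bia{\l}ynicki-Birula map identifies the space of modifications of type $\mu$ with $\sF$ \cite[Th.~3.4.5]{CS}. The lattice attached to $x\in\sF(C')$ is the translate of the standard one by $\mu_x(t)^{-1}$, for any cocharacter $\mu_x$ over $B^+_{\mathrm{dR}}(C')$ whose reduction defines $x$. The generic fibres of $\sE_b$ and $\sE_{b,x}$ agree. We write $\hgt$ and $\hgt_x$ for the two heights.

\begin{lemma}\label{modif}
Let $Q$ have type $\Delta\smallsetminus\{\alpha\}$. If $x$ lies in the Schubert cell indexed by $w\in W^\mu$ for a Borel subgroup of $Q_\infty$, then
\[
\hgt_x(Q)=\hgt(Q)-\langle\delta_\alpha,w\mu\rangle .
\]
\end{lemma}

\begin{proof}
This is standard; compare \cite[\S2]{CFS}. Choose a maximal torus of the Borel subgroup which fixes $x$, and lift it to a maximal torus of $Q$ over $B^+_{\mathrm{dR}}(C')$. We may take for $\mu_x$ the cocharacter $w\mu$ of this torus. It acts on $\det\fn_Q$ with weight $\langle\delta_\alpha,w\mu\rangle$, so the modification raises $\deg\fn_Q$ by this amount.
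\end{proof}

We call a parabolic subgroup \emph{destabilizing} for a bundle if all its vertices have negative height. The whole group, having no vertices, counts as destabilizing.

\begin{lemma}\label{incidence}
The pairs $(Q,x)$ such that $Q$ is destabilizing for $\sE_{b,x}$ and has type $I$ are the geometric points of a closed subsheaf
\[
\sY_I\subset\sX_{I,C}\times\sF_C .
\]
The fibre of $\sY_I$ over a geometric point $Q$ of $\sX_{I,C}$ is a closed union of Schubert cells for any Borel subgroup of $Q_\infty$. It contains the cell indexed by $w$ if and only if $Q\in\sX_I^{[w]}$.
\end{lemma}

\begin{proof}
It is enough to prove closedness for $I=\Delta\smallsetminus\{\alpha\}$. Apply the construction of $\sQ_{\alpha,-1}$ to the universal modification over $\sF_C$. This gives a proper $v$-sheaf. For $N$ large, multiplication by $t^N$ sends $\bigwedge^{n_\alpha}\ad\sE_{b,x}$ into $\sV_\alpha(N)$, so this sheaf maps to $\sX_{\alpha,N-1,C}\times\sF_C$. The image is closed and has the required points. It lies in $\sX_{I,C}\times\sF_C$ by Lemma~\ref{modif}.

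The description of the fibres also follows from Lemma~\ref{modif}. The union of cells is Zariski closed because $\langle\delta_\alpha,w\mu\rangle$ is nonincreasing for the Bruhat order.
\end{proof}

The $\sY_I$ form a diagram with an action of $J(\Q_p)\times\sg_{E_s}$. We have $\sY_\Delta=\sF_C$, and $\partial$ is the union of the images of the other $\sY_I$.

\subsection{Convexity of the height}
Fix a geometric point $x$ of $\partial$. In the rest of this section, degrees and heights refer to the unstable bundle $\sE=\sE_{b,x}$. Fix a maximal parabolic subgroup $Q_0\subset\GG$ of negative height, and a Borel subgroup $B_0\subset Q_0$.

Let $W_\kk$ be the relative Weyl group of $\GG$. For $y\in W_\kk$ put
\[
A(y)=\{\alpha\in\Delta:y\alpha>0\}.
\]
The element $y$ is the shortest in its coset modulo the Weyl group of type $I$ if and only if $I\subset A(y)$. In that case, the Bruhat cell of Borel subgroups in position $y$ relative to $B_0$ maps bijectively onto a Bruhat cell of parabolic subgroups of type $I$.

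\begin{lemma}\label{convex}
Let $B$ be a Borel subgroup in position $y$ relative to $B_0$, with vertices $Q_\alpha$. If $Q_\alpha$ has negative height for every $\alpha\notin A(y)$, then $Q_\alpha$ has negative height for some $\alpha\in A(y)$.
\end{lemma}

\begin{proof}
Choose a maximal split torus $S\subset B\cap B_0$. A rational character of $B$ defines a line bundle on the curve. Taking degrees gives a linear form $\deg_B$ on $X^*(S)_\Q$.

Order the weights $\chi$ of $S$ in the Lie algebra by a generic $B$-dominant cocharacter. This gives a $B$-stable filtration of $\ad\sE$ by subbundles. The graded piece $\gr_\chi$ has degree $\deg_B(\chi)$ times the multiplicity of $\chi$.

For a parabolic subgroup $Q\supset S$, let $\delta_Q\in X^*(S)$ be the character $\det\fn_Q$. The graded pieces of the induced filtration on $\fn_Q$ are subsheaves of full rank of the $\gr_\chi$, for $\chi$ a weight of $\fn_Q$. Therefore
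\begin{equation}\label{ineq}
\deg\fn_Q\leq\deg_B(\delta_Q),\qquad\text{with equality if }Q\supset B .
\end{equation}

The $\delta_{Q_\alpha}$ are positive multiples of the fundamental weights for $B$. Write $\delta_{Q_0}=\sum_\alpha c_\alpha\delta_{Q_\alpha}$. Then $c_\alpha$ has the sign of $\langle\delta_{Q_0},(y\alpha)^\vee\rangle$. As $\delta_{Q_0}$ is $B_0$-dominant, we have $c_\alpha\geq0$ for $\alpha\in A(y)$ and $c_\alpha\leq0$ otherwise. By \eqref{ineq},
\[
0<\deg\fn_{Q_0}\leq\sum_{\alpha\in\Delta}c_\alpha\deg\fn_{Q_\alpha}.
\]
The terms with $\alpha\notin A(y)$ are $\leq0$, so some term with $\alpha\in A(y)$ is positive.
\end{proof}

\subsection{Acyclicity of the destabilizing complex}
Let $T_I$ be the fibre of $\sY_I$ over $x$. It is proper over $T_\Delta=x$.

\begin{proposition}\label{acyclic}
The complex $\Tot\rg(T_\bullet,\Lambda)$ is acyclic.
\end{proposition}

\begin{proof}
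Enumerate $W_\kk=\{y_1,\dots,y_N\}$ compatibly with the Bruhat order. Let $T_I^{(i)}\subset T_I$ be the locus of subgroups containing a Borel subgroup in one of the positions $y_1,\dots,y_i$ relative to $B_0$. It is closed by Lemma~\ref{spaces}(2). These subsheaves form an increasing sequence of subdiagrams, with $T^{(0)}_\bullet=\emptyset$ and $T_\bullet^{(N)}=T_\bullet$. It suffices to show that each relative complex
\begin{equation}\label{relative}
\Tot\rg\big(T^{(i)}_\bullet,T^{(i-1)}_\bullet;\Lambda\big)
\end{equation}
is acyclic.

Put $y=y_i$ and $A=A(y)$. If $I\not\subset A$, then $y$ is not the shortest element of its coset, and $T_I^{(i)}=T_I^{(i-1)}$. So only the $I\subset A$ contribute to \eqref{relative}. For these $I$, the sheaves $T_I^{(i)}$ and $T_I^{(i-1)}$ are proper over $T_A^{(i)}$. By Lemma~\ref{fibrewise}, we may replace them by their fibres over a geometric point $Q$ of $T_A^{(i)}$.

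Suppose first that $Q\in T_A^{(i-1)}$. A point of $T_I^{(i)}\smallsetminus T_I^{(i-1)}$ lies in the cell of $y$, so it does not map to $T_A^{(i-1)}$. Hence $T_I^{(i)}$ and $T_I^{(i-1)}$ have the same fibre over $Q$, and every term vanishes.

Otherwise $Q$ contains a unique Borel subgroup $B$ in position $y$. Let $A^-$ be the set of $\alpha\in A$ for which the $\alpha$-vertex of $B$ has negative height. The vertices of $B$ indexed by $\Delta\smallsetminus A$ are those of $Q$, so $A^-\neq\emptyset$ by Lemma~\ref{convex}.

The fibre of $T_I^{(i-1)}$ over $Q$ is empty. Over any extension field, the only possible point of the fibre of $T_I^{(i)}$ is the subgroup of type $I$ containing $B$. It is destabilizing if and only if $A\smallsetminus I\subset A^-$. Being proper, this fibre is therefore isomorphic to the base point if $A\smallsetminus I\subset A^-$, and is empty if not. Up to a shift, the resulting complex is the augmented cochain complex of the simplex with vertex set $A^-$. It is acyclic.
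\end{proof}

\section{The main result}

We take $\Lambda=\Z/p^n$ in the next two propositions.

\subsection{The fundamental complex}

\begin{proposition}\label{fundamental}
There is an equivariant quasi-isomorphism $\rg_c(\Fa_C,\Lambda)\simeq\Tot\rg(\sY_\bullet,\Lambda)$.
\end{proposition}

\begin{proof}
Replace $\sY_\Delta=\sF_C$ by $\partial$ in the diagram $\sY_\bullet$. All terms of the new diagram are proper over $\partial$. Its total complex is acyclic by Proposition~\ref{acyclic} and Lemma~\ref{fibrewise}. Hence $\Tot\rg(\sY_\bullet,\Lambda)$ is the mapping fibre of $\rg(\sF_C,\Lambda)\to\rg(\partial,\Lambda)$. This is $\rg_c(\Fa_C,\Lambda)$ by \eqref{triangle}.
\end{proof}

\subsection{The key spectral sequence}
Evaluation on the classes of Schubert varieties gives
\[
H^j(\sF_C,\Lambda)=\bigoplus_{2l_{[w]}=j}\rho_{[w]} .
\]
This identification does not depend on the Borel subgroup, since $G$ is connected. The cohomology of a closed union of Schubert cells is the quotient obtained by restricting functions on $W^\mu$ to the set of cells that occur. This follows from the cohomology of affine spaces, as in \cite[\S5.5]{CDHN}, and holds for the associated adic spaces by \cite[Th.~3.7.2]{Hu}.

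Let $f_I:\sY_I\to\sX_{I,C}$ be the projection, and let $\iota_{[w]}:\sX^{[w]}_{I,C}\to\sX_{I,C}$ be the inclusion.

\begin{proposition}\label{leray}
There are equivariant isomorphisms, compatible with the maps for $I\subset I'$,
\[
\R^jf_{I*}\Lambda\simeq\bigoplus_{2l_{[w]}=j}\iota_{[w]*}\Lambda\otimes\rho_{[w]} .
\]
\end{proposition}

\begin{proof}
Both sides receive a natural map from the constant sheaf $H^j(\sF_C,\Lambda)$. By Lemma~\ref{incidence} and the preceding paragraph, at every geometric point these two maps are surjective and have the same kernel. All three sheaves are sheafifications of finitary presheaves. By Lemma~\ref{fibrewise}, the two maps of sheaves are surjective and have the same kernel. The compatibilities follow because both sides are quotients of the constant sheaf.
\end{proof}

Lemma~\ref{fibrewise} also shows that $\R\iota_{[w]*}\Lambda=\iota_{[w]*}\Lambda$. Filter $\rg(\sY_I,\Lambda)=\rg(\sX_{I,C},\R f_{I*}\Lambda)$ by the canonical truncations of $\R f_{I*}\Lambda$. This filtration is functorial in $I$, so it passes to the total complex. By Propositions~\ref{fundamental} and~\ref{leray}, we obtain a finite equivariant filtration of $\rg_c(\Fa_C,\Lambda)$ with graded pieces
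\[
\bigoplus_{l_{[w]}=l}\Tot\rg(\sX^{[w]}_{\bullet,C},\Lambda)\otimes\rho_{[w]}[-2l],\qquad0\leq l\leq d.
\]
The construction is functorial in $\Z/p^n$. Taking the derived limit, and then inverting $p$, gives the same statement for $\Z_p$ and $\Q_p$. The spectral sequence of this filtration is that of Theorem~\ref{main}(1). Its edge map
\begin{equation}\label{edge}
H^j_c(\Fa_C,\Lambda)\to E_2^{0,j}\subset H^j(\sF_C,\Lambda)
\end{equation}
is projection to the column $I=\Delta$, so it is the map induced by the open immersion.

\subsection{End of the proof for the admissible locus}
Let $b$ be basic. Part (2) of Theorem~\ref{main} follows from Proposition~\ref{galois} and the compatibility of the spectral sequence with extension of $C$.

Let $\varepsilon$ be the cyclotomic character. By (2), an element $g\in\sg_K$ acts on the row $j=2l$ by the scalar $\varepsilon(g)^{-l}$. The only differentials that can be nonzero are the $d_{2a+1}$ with $1\leq a\leq d$. They commute with $g$, so
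\begin{equation}\label{killed}
(\varepsilon(g)^a-1)\,d_{2a+1}=0 .
\end{equation}
Under the hypothesis of (3), we can choose $g$ such that all these scalars are units of $\Lambda$. Then the spectral sequence degenerates. The eigenspaces of $g$ are stable under $J(\Q_p)$ and split the filtration. This proves (3).

\subsection{The weakly admissible locus}
We now take the hypotheses of Theorem~\ref{old}, with $p$ arbitrary, and use only the $\Q_p$-parabolic subgroups of $J$. For a maximal one, define $\hgt_x(Q)$ by the formula of Lemma~\ref{modif} with $\hgt(Q)=0$. Thus $-\hgt_x(Q)$ is the degree of the filtration induced by $x$ on $\fn_Q\otimes C'$. By the criterion of Totaro and Orlik \cite[Prop.~5.8]{CDHN}, $x$ is weakly admissible if and only if all the $\hgt_x(Q)$ are nonnegative.

The analogue of $\sY_I$ in $X_I\times\sF_C$ is closed: it is the union of the translates of its fibre over $P_I$ by a compact subset of $J(\Q_p)$.

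The proof of Lemma~\ref{convex} applies to the adjoint group of $J$, with minimal parabolic subgroups in place of Borel subgroups and filtered vector spaces in place of bundles. Here $\deg_B(\chi)=\langle\chi,\mu_x\rangle$ for a rational character $\chi$ of $B$, where $\mu_x$ is a cocharacter of $B_{C'}$ defining $x$. The inequality \eqref{ineq} holds because a bijective filtered map does not decrease the degree.

The proofs of Propositions~\ref{acyclic}, \ref{fundamental} and~\ref{leray} are then unchanged. They give a spectral sequence converging to $H^*_c(\Fwa_C,\Lambda)$, in which $\sX_I^{[w]}$ is replaced, for $I\subset\Delta_J$, by $X_I$ if $I\supset I_{[w]}$ and by $\emptyset$ otherwise. By \cite[Prop.~6.1]{CDHN}, its $E_2$-term is the right-hand side of Theorem~\ref{old}.

Take $\Lambda=\Z_p$. The $E_2$-term is torsion-free, so \eqref{killed} implies degeneration. Put $H=H^m_c(\Fwa_C,\Z_p)$, and let $\gr_lH$ be the graded piece from the row $2l$. Choose $g\in\sg_K$ with $\varepsilon(g)$ of infinite order, and let $H_l\subset H$ be the kernel of $g-\varepsilon(g)^{-l}$. This submodule is saturated and $J(\Q_p)$-stable. The maps $\bigoplus_lH_l\to H$ and $H_l\to\gr_lH$ are injective, and their cokernels are killed by some $p^N$.

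It follows that $H_l/p$ is a subquotient of $(\gr_lH)/p^{N+1}$. So it has finite length, and its constituents are of the form $v_I(\F_p)$ with $|\Delta_J\smallsetminus I|=m-2l$. The $v_I(\F_p)$ are irreducible and pairwise non-isomorphic, by Grosse-Kl\"onne, Herzig and Ly (see \cite[Prop.~2.5, Prop.~6.3]{CDHN}). Hence the sum of the submodules $H_l/p\subset H/p$ is direct. Therefore $\bigoplus_lH_l$ is saturated in $H$, and must equal $H$. In particular $H_l\simeq\gr_lH$.

The same disjointness of constituents gives $\Hom_{J(\Q_p)}(H_l,H_{l'})=0$ for $l\neq l'$, so each $H_l$ is stable under $\sg_{E_s}$. This proves Theorem~\ref{old} for $\Z_p$ and $\Q_p$. As all the groups are torsion-free, reduction modulo $p^n$ proves it for $\Z/p^n$. The proof of Theorem~\ref{main} is complete.\qed

\section{Examples}

We prove Theorem~\ref{sharp}. Let $G=\GL_h$ and $\mu=(1^k,0^{h-k})$. We view $\sE_b$ as a vector bundle, a point $x\in\sF$ as a $k$-dimensional subspace of its fibre at $\infty$, and maximal parabolic subgroups as subbundles $\sM\subset\sE_b$. The modification raises the degree of $\sM$ by $\dim(x\cap\sM_\infty)$.

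The set $W^\mu$ consists of the subsets $w=\{w_1<\dots<w_k\}$ of $\{1,\dots,h\}$, and the length of $w$ is $\sum_i(w_i-i)$. Put $c_j(w)=|w\cap[1,j]|$. For $\sM$ of rank $j$,
\begin{equation}\label{gln}
\hgt(\sM)=j\deg\sE_b-h\deg\sM,\qquad\langle\delta_j,w\mu\rangle=h\,c_j(w)-jk .
\end{equation}
The first formula defines the height of any subsheaf.

\subsection{Simple $p$-divisible groups}
We take the data of Theorem~\ref{sharp}(1), with $s=h$. Thus $q=p^h$, and $\sE_b=\sO(-k/h)$ is stable. By \eqref{gln}, a subbundle $\sM$ of rank $j$ satisfies the bound attached to $w$ if and only if
\begin{equation}\label{bound}
-\deg\sM\leq c_j(w)-1 .
\end{equation}
For $0<j<h$, stability gives $-\deg\sM>jk/h$.

\subsubsection{A cell which sees only one rank}
From $eh=rk+1$ and $2\leq k\leq h-2$ we get $e<r$, $e<k$ and $k-e<h-r$. We may therefore take
\[
w=\{r-e,\dots,r\}\cup\{\text{the last $k-e-1$ elements of }[1,h]\}.
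\]
Its length is $l$, and $c_r(w)=e+1$. For $a\geq1$, within the range $0<r\pm a<h$, we have
\[
c_{r-a}(w)-1=\max(-1,e-a),\qquad c_{r+a}(w)-1=\max\big(e,\ k-1-(h-r-a)\big).
\]
Now $h(e-a)-(r-a)k=1-a(h-k)<0$ and $he-(r+a)k=1-ak<0$. Also $k-1-(h-j)<jk/h$ for $j<h$. So $c_j(w)-1<jk/h$ for $j\neq r$.

Hence the only proper nonzero subbundles satisfying \eqref{bound} have rank $r$ and degree $-e$, that is, rank $r$ and height $1$. Let $Z$ be the space of these subbundles. Then
\begin{equation}\label{isolated}
v^i_{[w]}(\Lambda)=\widetilde H^{i-1}(Z_C,\Lambda).
\end{equation}

\subsubsection{The subbundles of height one}
A subsheaf of $\sE_b$ of rank $j$ and height $a$ has slope $-k/h-a/(jh)$, and $a\geq1$ if $0<j<h$. So every subsheaf of rank less than $r$ has slope less than $-e/r$. Thus each point of $Z$ is stable, and isomorphic to $\sM_0=\sO(-e/r)$.

Conversely, the image of a nonzero map $\sM_0\to\sE_b$ has slope at least $-e/r$. By the same bound it has rank $r$ and is saturated. Therefore, over $\F_{p^{rh}}$,
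\[
Z=\big(\BC(\sM_0^\vee\otimes\sE_b)\smallsetminus0\big)/D^*,\qquad D=\End(\sM_0).
\]
Here $D$ is a division algebra of degree $r$, and $\sM_0^\vee\otimes\sE_b\simeq\sO(1/rh)$. The Banach--Colmez space of this bundle is the universal cover of the one-dimensional formal group over $\F_{p^{rh}}$ with $[p](u)=u^{p^{rh}}$ \cite[II.2.2]{FS}. So
\[
Z_{\F_{p^{rh}}}=(\Spa\KK)/D^*,\qquad\KK=\F_{p^{rh}}((u^{1/p^\infty})),
\]
and $\sO_D^*$ acts faithfully on $\KK$, by automorphisms of the formal group.

\begin{lemma}\label{norms}
The field $L'=\KK^{\sO_D^*}$ is perfectoid, and $\KK$ is the completion of a Galois extension of $L'$ with group $\sO_D^*$.
\end{lemma}

\begin{proof}
We take limits of norms, as in the theory of the field of norms \cite{Wi}. For $m\geq1$ put $\Gamma_m=1+p^m\sO_D$. Then $|\Gamma_m/\Gamma_{m+1}|=p^{r^2}$, and $\gamma(u)/u\equiv1$ modulo $u^{p^{mrh}-1}$ for $\gamma\in\Gamma_m$. For $j\geq m$, choose a set $R$ of representatives of $\Gamma_m/\Gamma_j$, and put
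\[
u_{m,j}=\Big(\prod_{\gamma\in R}\gamma(u)\Big)^{1/|R|}\in\KK .
\]
Changing $R$, or passing from $j$ to $j+1$, multiplies this element by a unit $z$ such that $z-1$ has $u$-adic valuation at least $(p^{jrh}-1)/p^{jr^2}$. This tends to infinity with $j$, because $h>r$.

So $u_m=\lim_ju_{m,j}$ exists and is fixed by $\Gamma_m$, and $u_m\to u$. The perfect subfield $\bigcup_m\KK^{\Gamma_m}$ is therefore dense in $\KK$. By Artin's lemma it is Galois over $L'$ with group $\sO_D^*$. In particular, the complete perfect field $L'$ is nontrivially valued, hence perfectoid.
\end{proof}

Let $\widetilde Z\subset\BC((\bigwedge^r\sE_b)(e))$ be the space of nonzero decomposable sections, over $\F_q$. Such a section is automatically saturated, since $-e$ is the largest degree of a subbundle of rank $r$. So $\widetilde Z$ is a $\Q_p^*$-torsor over $Z$.

Over $\F_{p^{rh}}$, the determinant identifies $\widetilde Z$ with the quotient of $\Spa\KK$ by the elements of $D^*$ of reduced norm $1$. By Lemma~\ref{norms} and Galois descent,
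\[
\widetilde Z/\Z_p^*=\Spa L,\qquad L\otimes_{\F_q}\F_{p^{rh}}=L',
\]
for a perfectoid field $L$, on which $J(\Q_p)$ acts.

A section $v$ of $(\bigwedge^r\sE_b)(e)$ satisfies $p^{rk}\varphi^h(v)=p^{eh}v$, that is, $\varphi^h(v)=pv$. So $p\in\Q_p^*$ acts on $\Spa L$ as the $q$-Frobenius. By \eqref{quotient},
\begin{equation}\label{ZL}
\rg(Z_C,\Lambda)=\rg(\sg_L,\Lambda).
\end{equation}
A field of characteristic $p$ has $p$-cohomological dimension at most $1$. With \eqref{isolated}, this gives the formula for $v^i_{[w]}(\Lambda)$ in Theorem~\ref{sharp}(1).

\subsubsection{Infinite length}

\begin{lemma}\label{infinite}
The space $H^1(\sg_L,\F_p)$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Let $\phi$ be the $p$-th power map. The space in question is $L/(\phi-1)L$. It surjects onto $M/(\phi-1)M$, where
\[
M=L/\sO_L\ \subset\ \KK/\sO_\KK=\bigoplus_{a\in\Z[1/p],\ a<0}\F_{p^{rh}}\,u^a .
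\]
The right-hand side is a free module over the principal ideal domain $\F_p[\phi^{\pm1}]$. Hence $M$ is free too. Take $z\in L$ with $|z|>1$. The $z^a$, for positive integers $a$ prime to $p$, are linearly independent in $M$, because the $z^{ap^j}$ with $j\in\Z$ have distinct absolute values. So $M$ has infinite rank.
\end{proof}

The module $H^1(\sg_L,\Z_p)$ is torsion-free and surjects onto $H^1(\sg_L,\F_p)$, so it has infinite rank. By Theorem~\ref{main}(3) with $\Lambda=\Q_p$, the module $H=H_c^{2l+2}(\Fa_C,\Z_p)$ has infinite rank. It is derived $p$-complete, so $H/p$ is infinite by Nakayama's lemma. Since $H/p$ embeds in $H_c^{2l+2}(\Fa_C,\F_p)$, the latter is infinite-dimensional.

The group $J(\Q_p)$ acts on this space through its quotient by the centre, which is compact. By the spectral sequence, the space has a finite filtration by subrepresentations with smooth graded pieces. Its irreducible subquotients are therefore finite-dimensional, and it has infinite length. This proves Theorem~\ref{sharp}(1).

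\subsection{The Grassmannian of planes in dimension five}
Let $(k,h)=(2,5)$, so that $r=2$, $e=1$ and $l=0$. The inequality $c_j(w)-1>2j/5$ holds only for $w=\{1,2\}$ and $j=2$. Thus the only nonempty $\sY_I$ with $I\neq\Delta$ is the graph of the map $Z_C\to\sF_C$, $\sM\mapsto\sM_\infty$. By Proposition~\ref{fundamental}, $\rg_c(\Fa_C,\Lambda)$ is the mapping fibre of $\rg(\sF_C,\Lambda)\to\rg(Z_C,\Lambda)$. Together with \eqref{ZL}, this gives all the groups in Theorem~\ref{sharp}(2).

Take $\Lambda=\Q_p$ and twist the exact sequence by $\Q_p(1)$. Its quotient is spanned by the first Chern class of the tautological plane bundle. So its extension class is the image of $c_1(\det\sM_\infty)$ in
\[
H^1\big(\sg_{E_s},H^1(Z_C,\Q_p(1))\big)
\]
under the Hochschild--Serre map for $Z\times\Spd E_s$.

The line bundle $\det\sM_\infty$ is associated with the torsor $\widetilde Z$ and the inclusion $\Q_p^*\subset E_s^*$. Its Chern class therefore comes from $H^2(\sg_{E_s}\times\Q_p^*,\Q_p(1))$. The restriction of this universal class to $\Q_p^*$ is Galois invariant, hence zero. So it defines an element of $H^1(\sg_{E_s},\Hom(\Q_p^*,\Q_p(1)))$. Restricting to $p^\Z$ shows that the value of this element at $p$ is, up to sign, the Kummer class of $p$, which is nonzero.

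Finally, $\widetilde Z_C$ is a quotient of a punctured perfectoid open disc, so it is connected. Hence $\Hom(\Q_p^*,\Q_p)\to H^1(Z_C,\Q_p)$ is injective. Galois acts trivially on both sides, so it is a split injection of Galois modules. The extension class is therefore nonzero. This proves Theorem~\ref{sharp}(2).

\subsection{Failure of degeneration}
Put $N=4$ if $p$ is odd, and $N=5$ if $p=2$. Put $m=N(p-1)-1$ and $h=2m+1$. Then
\[
p\nmid N,\qquad 2p-2\leq m-1,\qquad 2m<8p .
\]
Take $k=1$ and $\sE_b=\sO(1/h)$. Then $\sF=\mathbf P^{2m}$, and $\Fa$ is the locus where $\sE_{b,x}\simeq\sO(2/h)$. It is the admissible locus of a basic local Shimura datum for the inner form $\Aut(\sO(2/h))$ of $\GL_h$.

A proper nonzero subbundle $\sM\subset\sE_b$ has degree $\leq0$. It is destabilizing for $\sE_{b,x}$ if and only if it has degree $0$ and rank $\leq m$, and $x\subset\sM_\infty$. For the cell $w$ of dimension $m$, all the $\sX_I^{[w]}$ with $I\neq\Delta$ are thus empty. So $E_2^{0,2m}=H^{2m}(\sF_C,\F_p)$.

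Suppose that the spectral sequence degenerates for $\Lambda=\F_p$. By \eqref{edge}, the $m$-th power $\eta^m$ of the hyperplane class then vanishes on $\partial$. Let $Z$ now be the space of subbundles $\sM$ of rank $m$ and degree $0$, and put $\sN=\sE_b/\sM$. The bundle of lines in $\sM_\infty$ over $Z_C$ maps to $\partial$, so $\eta^m$ vanishes on it. By the projective bundle formula, $c_i(\sM_\infty)=0$ for all $i>0$. The fibre of $\sE_b$ at $\infty$ is constant, so the Whitney formula gives
\begin{equation}\label{chern}
c_{p-1}(\sN_\infty)=0\quad\text{in }H^{2p-2}(Z_C,\F_p).
\end{equation}
We show that this is false.

The bundle $\sN$ has degree $1$ and positive slopes, so at each geometric point it is isomorphic to $\sN_0=\sO(1/(m+1))$. The image of a nonzero map $\sE_b\to\sN_0$ has positive degree and slope at most $1/(m+1)$, so the map is surjective. Taking $q=p^{h(m+1)}$, we get
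\[
Z=U/D^*,\qquad U=\BC(\sE_b^\vee\otimes\sN_0)\smallsetminus0,\qquad D=\End(\sN_0).
\]
The bundle $\sN_\infty$ is associated with the standard representation $D^*\to\GL_{m+1}(C)$.

\begin{lemma}\label{injective}
The map $H^j(D^*,\F_p)\to H^j(Z_C,\F_p)$ is injective for $j\leq m-1$.
\end{lemma}

\begin{proof}
The bundle $\sE_b^\vee\otimes\sN_0$ is semistable of degree $m$ and rank $h(m+1)$. Its Banach--Colmez space is the universal cover of a formal $p$-divisible group of dimension $m$ over $\F_q$ \cite[II.2.5]{FS}, on which $p^m$ acts as the $q$-Frobenius. So $U$ is the diamond of the analytic locus $U_0$ of $\Spa(R,R)$, where $R=\F_q[[u_1,\dots,u_m]]$.

The groups $H^i(U_0,\sO)$ agree with those of the punctured spectrum of $R$. To see this, blow up the closed point, apply the theorem on formal functions to the multiples of the exceptional divisor, and pass to the direct limit. Thus $H^0(U_0,\sO)=R$, and $H^i(U_0,\sO)=0$ for $0<i<m-1$.

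The map $z\mapsto z^p-z$ is bijective on the maximal ideal of $R$. By the Artin--Schreier sequence, the cone of $\rg(\Spd\F_q,\F_p)\to\rg(U,\F_p)$ therefore lies in degrees $\geq m-1$. By \eqref{quotient}, this map is identified with
\[
\rg(p^{m\Z},\F_p)\to\rg(U_C/p^{m\Z},\F_p).
\]
Take cohomology of the profinite group $D^*/p^{m\Z}$. We find that the cone of $\rg(D^*,\F_p)\to\rg(Z_C,\F_p)$ also lies in degrees $\geq m-1$.
\end{proof}

The division algebra $D$ has degree $N(p-1)$, so it contains $\Q_p(\mu_p)$. The restriction of the standard representation to $\mu_p\subset D^*$ is the sum of $N$ copies of each nontrivial character. Its total Chern class is
\[
\prod_{a\in\F_p^*}(1+a\xi)^N=(1-\xi^{p-1})^N,
\]
where $\xi$ generates $H^2(\Z/p,\F_p)$. As $p\nmid N$ and $\xi$ is not nilpotent, the class $c_{p-1}$ is nonzero in $H^{2p-2}(D^*,\F_p)$. By Lemma~\ref{injective} it remains nonzero on $Z_C$. This contradicts \eqref{chern} and proves Theorem~\ref{sharp}(3).\qed

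\appendix
\section{Cohomology of $v$-sheaves}

Here $\Lambda=\Z/p^n$, all $v$-sheaves and $v$-stacks are small, and $\rg$ is $v$-cohomology. On locally spatial diamonds it agrees with \'etale cohomology \cite[\S14]{Sch}.

\subsection{Proper $v$-sheaves}
We use the following facts from \cite[\S\S10, 12, 18]{Sch}. The quotient of a proper $v$-sheaf by a closed equivalence relation is proper. A morphism of proper $v$-sheaves has closed image, and it is an isomorphism if it is bijective on all geometric points. A closed subsheaf is determined by its geometric points.

Let $\Omega\subset\sF_C$ be a partially proper open subspace, with complement $\partial$. Then $\partial$ is the intersection of its quasi-compact open neighbourhoods. Its cohomology, as a $v$-sheaf or as a pseudo-adic space, is the direct limit of theirs (\cite[Prop.~14.9]{Sch}, \cite[\S2.4]{Hu}). So the usual triangle
\begin{equation}\label{triangle}
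\rg_c(\Omega,\Lambda)\to\rg(\sF_C,\Lambda)\to\rg(\partial,\Lambda)
\end{equation}
holds with $v$-cohomology.

\subsection{Testing on geometric points}
Let $Z$ be a $v$-sheaf. Call a presheaf of abelian groups on affinoid perfectoid spaces $\Spa(R,R^+)$ over $Z$ \emph{finitary} if it does not depend on $R^+$ and takes cofiltered limits to direct limits. Finitary presheaves are stable under kernels, cokernels and extensions.

\begin{lemma}\label{fibrewise}
\leavevmode
\begin{enumerate}
\item If $Y\to Z$ is quasi-compact and quasi-separated, then $S\mapsto H^j(Y\times_ZS,\Lambda)$ is finitary.
\item A finitary presheaf which vanishes on all geometric points has zero sheafification.
\item Let $Y_\bullet$ be a finite cubical diagram of $v$-sheaves proper over $Z$. If $\Tot\rg(Y_{\bullet,z},\Lambda)$ is acyclic for every geometric point $z$ of $Z$, then $\Tot\rg(Y_\bullet,\Lambda)$ is acyclic.
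\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use a hypercover to reduce to the case where $Y$ and $Z$ are affinoid perfectoid. Compatibility with limits is then \cite[Prop.~14.9]{Sch}. Independence of the ring of integral elements follows from the Artin--Schreier sequence: $\rg(\Spa(R,R^+),\F_p)$ is the complex $R\to R$, $z\mapsto z^p-z$.

For (2), the limit of the affinoid \'etale neighbourhoods of a point of $S$ is some $\Spa(C',C'^+)$. The presheaf vanishes there, so each of its sections over $S$ vanishes on an \'etale cover.

For (3), the cohomology presheaves of $S\mapsto\Tot\rg(Y_\bullet\times_ZS,\Lambda)$ are finitary by (1). By (2), the total complex of the derived direct images of $\Lambda$ on $Z$ is acyclic. Now take $\rg(Z,-)$.
\end{proof}

This lemma also gives the projective bundle formula over any $v$-stack over $C$. Chern classes of vector bundles are then defined in the usual way.

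\subsection{Drinfeld's lemma}
For a $v$-stack $Z$ over $\F_q$, put $Z_C=Z\times_{\F_q}\Spd C^\flat$. Let $\Fr_Z$ and $\Fr_C$ be its two partial $q$-Frobenius maps. Their product is the absolute Frobenius, which induces the identity of the constant sheaf $\Lambda$, and hence of $\rg(Z_C,\Lambda)$, functorially in $Z$.

\begin{lemma}\label{drinfeld}
There is a functorial distinguished triangle
\[
\rg(Z,\Lambda)\to\rg(Z_C,\Lambda)\xrightarrow{\Fr_C-1}\rg(Z_C,\Lambda).
\]
\end{lemma}

\begin{proof}
Pullback maps the first term to the mapping fibre of $\Fr_C-1$. By descent we may assume that $Z=\Spa(R,R^+)$ is affinoid perfectoid. By d\'evissage and the Artin--Schreier sequence, we may replace $\Lambda$ by $\sO$.

A pseudo-uniformizer $\varpi$ makes $R$ a Banach space over $F=\F_q((\varpi))$. Let $B$ be the Fr\'echet algebra of functions on the punctured open unit disc over $C^\flat$ with coordinate $\varpi$. It is the limit of the algebras $B_i$ of an increasing sequence of closed annuli. The space $Z_C$ is the increasing union of affinoid perfectoid spaces with rings $R\,\widehat\otimes_FB_i$, and the restriction maps have dense image. Hence $\rg(Z_C,\sO)=R\,\widehat\otimes_FB$.

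On $B$, the map $\Fr_C$ raises the coefficients of a Laurent series to the $q$-th power. Every $a\in C^\flat$ can be written $z^q-z$ with $|z|\leq|a|$. So the sequence
\[
0\to F\to B\xrightarrow{\Fr_C-1}B\to0
\]
is exact, and it is strict by the open mapping theorem. It remains exact after applying $R\,\widehat\otimes_F-$, because a Banach space over the discretely valued field $F$ is orthonormalizable.
\end{proof}

Since $\Fr_Z$ and $\Fr_C$ act on $\rg(Z_C,\Lambda)$ by inverse automorphisms, the lemma can be restated as a functorial quasi-isomorphism
\begin{equation}\label{quotient}
\rg\big([Z_C/\Fr_Z^{\Z}],\Lambda\big)\simeq\rg(Z,\Lambda).
\end{equation}

\end{document}
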